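\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{intu}{Intuition}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ZR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ZS}{\mathbb{S}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Spherical average Fourier decay]{Spherical average Fourier decay of fractal measures in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

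\begin{abstract}
Write the spherical average Fourier decay rate of $\al$-dimensional measures in $\ZR^d$ as $\al-1+(d-\al)/D$. Du and Zhang proved that $D\le d$, and examples of Du show that $D\ge\lfloor\al\rfloor$. We prove that $D\le\lfloor\al\rfloor+C\sqrt{1-\al/d}$, provided that $\al\ge(1-c)d$ and $\al$ is not just below an integer. In every fixed codimension this determines the exponent in Mattila's problem up to $O(d^{-5/2})$. The proof combines a structure theorem for sets that nearly saturate weighted $L^2$ restriction estimates with a bound on the number of times at which a sparse Schr\"odinger wave can refocus.
\end{abstract}

\maketitle

\section{Introduction}

For a positive measure $\mu$ on the unit ball of $\ZR^d$, let $c_\al(\mu)=\sup_{x,r}r^{-\al}\mu(B(x,r))$. The decay rate $\beta_d(\al)$ is the supremum of all $\beta$ such that
\[
\|\widehat\mu(R\,\cdot)\|_{L^2(\ZS^{d-1})}^2\le C_{d,\al,\beta}\,c_\al(\mu)\|\mu\|R^{-\beta}
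\]
for all such $\mu$ and all $R\ge1$.

Mattila \cite{M87,M04} asked for the value of $\beta_d(\al)$. It equals $\al$ when $\al\le\frac{d-1}2$, and Wolff \cite{W} completed its determination in the plane. In higher dimensions, after work that includes \cite{E,LR,DGOWWZ}, the fractal $L^2$ estimate of Du and Zhang \cite{DZ} gave
\begin{equation}\label{DZ}
\beta_d(\al)\ge\al-1+\frac{d-\al}{d},\qquad \frac d2<\al<d.
\end{equation}
In the other direction, Du \cite[Theorem 1.1]{Du} refined an example of Luc\`a and Rogers \cite{LR} and showed that
\begin{equation}\label{Du}
\beta_d(\al)\le\al-1+\frac{d-\al}{\lfloor\al\rfloor},\qquad d\ge4,\quad \frac d2<\lfloor\al\rfloor<d.
\end{equation}
For the paraboloid, \eqref{DZ} is sharp when $\al\ge d-1$ \cite{Du}, so in that range no argument based on curvature alone can improve it. Zhao and Zhao \cite{ZZ} recently settled the paraboloid in $\ZR^3$.

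We show that for the sphere in high dimensions the truth is very close to \eqref{Du}.

\begin{theorem}\label{thm-decay}
For every $0<b\le1$ there are $c,C>0$ with the following property. If $(1-c)d\le\al<d$ and $\al-\lfloor\al\rfloor\le1-b$, then
\[
\beta_d(\al)\ge\al-1+\frac{d-\al}{\lfloor\al\rfloor+C\sqrt{1-\al/d}}.
\]
\end{theorem}

When $\al=(1-\gamma)d$, the bounds \eqref{DZ} and \eqref{Du} differ by at least $\gamma^2$. Theorem \ref{thm-decay} leaves a gap of $O(\gamma^{3/2}/d)$. In fixed codimension it identifies the first term on which the two bounds disagree.

\begin{corollary}\label{cor}
Fix $\om>0$. As $d\to\infty$,
\[
\beta_d(d-\om)=d-\om-1+\frac{\om}{d}+\frac{\om\lceil\om\rceil}{d^2}+O_\om(d^{-5/2}).
\]
\end{corollary}

Both statements come from a weighted estimate for $Ef(x)=\int_{\ZS^{d-1}}e^{ix\cdot\xi}f(\xi)\,d\sigma(\xi)$, which is our main result.

\begin{theorem}\label{thm-main}
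For every $0<b\le1$ there are $c,C_*>0$ such that the following holds for $\al$ as in Theorem \ref{thm-decay}. If $R\ge1$ and $\mu$ is a measure on $B(0,R)$ with $\mu(B(x,r))\le r^\al$ for all $x$ and all $r\ge1$, then
\[
\int|Ef|^2\,d\mu\lesssim R^{1-2\nu}\|f\|_2^2,\qquad 2\nu=\frac{d-\al}{\lfloor\al\rfloor+C_*\sqrt{1-\al/d}}.
\]
\end{theorem}

\begin{remark}
These results fall short of a solution to Mattila's problem. They give no exact value of $\beta_d(\al)$, and they say nothing in low dimensions or for $\al$ near $d/2$. See Subsection \ref{sec-rmk}.
\end{remark}

The proof has two parts. First we show that a set which violates Theorem \ref{thm-main} has nearly the same covering numbers as Du's lattice example up to scale $R^{1/2}$. The reason is that the scales at which interference takes place must have a small sumset (Proposition \ref{prop}). Then we make one broad-narrow decomposition, in the manner of Bourgain and Guth \cite{BG} and of \cite{DZ}. In the narrow case we write the measure on the sphere as an integral of Schr\"odinger multipliers, as in the circle method, and show that few times contribute (Lemma \ref{lem-res}). This step separates the sphere from the paraboloid.

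The closest precedent for the first part is \cite{ZZ}. That paper follows chains of wave packets, converts growth of energy into branching in time, telescopes along antidiagonals in a two-parameter family of tubes, and adds sets of scales. All four devices appear below. Where \cite{ZZ} uses projection theorems, we use a direct invariance argument that works in any dimension. The idea that invariance forces a measure to be saturated along a subspace is from Hochman \cite{H}. Lemma \ref{lem-res} adapts the multiplicative inequality of Bentkus and G\"otze \cite{BeG} from lattices to sets of small doubling.

Section \ref{sec-app} deduces Theorem \ref{thm-decay} and Corollary \ref{cor}. Section \ref{sec-pf} proves Theorem \ref{thm-main} from Proposition \ref{prop}, and Section \ref{sec-prop} proves that proposition.

\vspace{.1in}
\noindent\textbf{Notation.} The letter $C$ denotes constants that depend only on $b$; in particular they do not depend on $d$. Constants implicit in $\lesssim$ and $\sim$ may depend on $d$ and $\al$. We write $A\lessapprox B$ for $A\le R^{o(1)}B$ as $R\to\infty$ with $d,\al$ fixed. Orthogonal projection onto $V$ is $\pi_V$, and $2A=\{2s:s\in A\}$.

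\section{Consequences of Theorem \ref{thm-main}}\label{sec-app}

\begin{proof}[Proof of (Theorem \ref{thm-main} $\implies$ Theorem \ref{thm-decay})]
Apply Theorem \ref{thm-main} to $R^\al c_\al(\mu)^{-1}\mu(\cdot/R)$. If $\|f\|_2=1$, then
\[
\Big|\int\widehat\mu(R\xi)\overline{f(\xi)}\,d\sigma\Big|^2\le\|\mu\|\int|Ef(Rx)|^2d\mu(x)\lesssim c_\al(\mu)\|\mu\|R^{1-2\nu-\al}.
\]
Hence $\beta_d(\al)\ge\al-1+2\nu$.
\end{proof}

\begin{proof}[Proof of (Theorem \ref{thm-decay} $\implies$ Corollary \ref{cor})]
Take $b=1+\om-\lceil\om\rceil$. For large $d$, Theorem \ref{thm-decay} and \eqref{Du} give $\beta_d(d-\om)=d-\om-1+\om/(d-\lceil\om\rceil)+O_\om(d^{-5/2})$. Expand the fraction.
\end{proof}

\section{Main structural proposition and proof of Theorem \ref{thm-main}}\label{sec-pf}

Set
\[
\om=d-\al,\quad k=\lfloor\al\rfloor,\quad m=d-k,\quad\delta=\sqrt{\om/d},\quad\eta=C_*\delta,\quad\la=\frac{\nu}{d\delta}.
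\]
Thus $\om/2=(k+\eta)\nu$. We choose $C_*$ in Subsection \ref{sec-nr} and then take $c$ small. In particular $\eta\le1$, and no constant $C$ depends on $C_*$. Since $\om\ge b$, the number $\delta\le\sqrt c$ is small and $d\delta\ge b/\sqrt c$ is large. We will often use
\[
\nu\le\delta^2,\qquad m\le C\om,\qquad \nu\le d\la\le\delta,\qquad \om\la=\delta\nu.
\]

Suppose that the theorem fails. Then along a sequence $R\to\infty$ there are $\mu,f$ with $\|f\|_2=1$ and $\int|Ef|^2d\mu\ge R^{1-2\nu}$. Keep each lattice unit cube $q$ independently with probability $d^{-\al/2}\mu(q)$. By Chernoff's inequality, outside an event of probability $R^{-10d}$ every ball of radius $r\ge1$ meets $\lesssim r^\al\log R$ of the cubes kept. So some union $X$ of unit cubes has this property and satisfies
\begin{equation}\label{large}
\sum_{q\subset X}\sup_q|Ef|^2\gtrapprox R^{1-2\nu}.
\end{equation}
By pigeonholing, we may assume that these suprema are comparable to each other. We pigeonhole again, from small scales to large, at a slowly growing number of geometrically spaced scales. At each of them the dyadic cubes that meet $X$ then contain equal portions of $X$, up to a factor $R^{o(1)}$.

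Passing to a subsequence, we obtain a nondecreasing $d$-Lipschitz function $h$ on $[0,1]$, the \emph{profile} of $X$, with these properties:
\begin{itemize}
\item $h(0)=0$, $h(s)\ge\om s$ and $|X|=R^{d-h(1)+o(1)}$;
\item for $s\le s'$, the part of $X$ in any $R^{s'}$-ball is covered by $\lessapprox R^{d(s'-s)-h(s')+h(s)}$ balls of radius $R^s$.
\end{itemize}
In particular $X$ has density $\lessapprox R^{-h(s)}$ in every $R^s$-ball.

\begin{proposition}\label{prop}
For every $\e>0$ there are step functions $n:[0,1)\to\{0,\dots,d\}$ and $p:[0,1)\to[0,\infty)$, extended by zero, such that:
\begin{enumerate}
\item[(a)] $\int p\le2\nu+\e$;
\item[(b)] $h(s_2)-h(s_1)\le\int_{s_1}^{s_2}n+2\int_{s_1}^{2s_2}p+\e$ whenever $0\le s_1\le s_2\le1$;
\item[(c)] if $s<1/2$ and $n(s)>0$, then $p(2s)\ge1$;
\item[(d)] if $s+u<1$ and $n(s)+n(u)>d$, then $p(s+u)\ge1$.
\end{enumerate}
\end{proposition}

\begin{intu}
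Only a fraction $R^{-2\nu}$ of the mass of the wave lies on $X$, and $p(\tau)$ is the rate at which mass is lost at time scale $R^\tau$. The integer $n(s)$ counts the directions in which $X$ is sparse at scale $R^s$ without a direct loss of mass. In Du's example, $n=k$ on $[0,\nu]$, $n=m$ on $[1/2,1)$, and $p=1$ on $[0,2\nu]$. Condition (d) leaves little room for anything else.
\end{intu}

\subsection{The profile}

\begin{lemma}\label{lem-prof}
We have $h(1/2)\le\om/2+C\nu$, and
\begin{align}
h(s)&\ge k\min(s,\nu)-Cd\la &&(0\le s\le1),\label{h1}\\
h(s)&\ge\om/2-2(2\nu-s)_+-C\delta\nu &&(3\nu/2\le s\le1).\label{h2}
\end{align}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop} with $\e=\nu/(10d)$. Let
\[
A=\{s<1/2:n(s)>d/2\},\qquad \Delta=2\nu+2\e-2|A|.
\]
By (a) and (c), $\Delta\ge\e$, the function $p-1_{2A}$ is nonnegative with integral less than $\Delta$, and $\{s<1/2:n(s)>0\}\setminus A$ has measure at most $\Delta/2$. Hence (b) gives
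\begin{equation}\label{base}
k\nu\le h(1/2)\le\int_An+\frac{d\Delta}4+5\nu.
\end{equation}
Since $n\le d$, it follows that $\Delta\le4(m+6)\nu/d\le C\delta^2\nu$.

By (d), $|A+A|\le2|A|+\Delta<3|A|$. Ruzsa's form \cite{R} of Freiman's theorem says that $|A+A|<3|A|$ implies $\operatorname{diam}A\le|A+A|-|A|$. So the closed convex hull $I=[a_0,a_1]$ of $A$ satisfies $|I\setminus A|\le\Delta$. Also $\{p\ge1\}\setminus2I$ has measure less than $\Delta$.

Let $n^*$ be the largest integer with $|\{u\in A:n(u)\ge n^*\}|>\Delta$. From \eqref{base},
\[
k\nu\le h(1/2)\le(n^*+6)\nu-\int_A(n^*-n)_+-\Big(\frac{3n^*}2-\frac{5d}4\Big)\Delta.
\]
This first shows $n^*\ge0.9d$. With $y=n^*-k+7$, it then shows $1\le y\le m+7$ and
\begin{equation}\label{ybounds}
h(1/2)\le\om/2+y\nu,\qquad d\Delta\le10y\nu,\qquad\int_I(n^*-n)_+\le11y\nu.
\end{equation}

Note that $2\Delta\le y\la\le C\delta\nu\le|I|$. Call $s<1/2$ \emph{far} if $\dist(s,I)\ge y\la$. For such $s$, the set of $u\in I$ with $p(s+u)<1$ has measure at least $y\la/2$. By \eqref{ybounds} it contains a point with $n(u)\ge n^*-22d\delta$. Thus (d) gives $n(s)\le Cd\delta$, and
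\begin{equation}\label{far}
\int_{\rm far}n\le Cd\delta\Delta\le Cy\delta\nu.
\end{equation}
If $a_0\ge2y\la$, then all $s\le a_0/2$ are far, and (b) gives $\om a_0/2\le h(a_0/2)\le Cy\delta\nu$. In either case $a_0\le Cy\la$. Therefore $a_1\le\nu+Cy\la\le2\nu$.

We bound $y$ by looking at the scales above $1/2$. If $1/2\le s<1-a_1$, then $s+I$ misses $2I$. Some $u\in A$ then has $n(u)\ge n^*$ and $p(s+u)<1$, so $n(s)\le d-n^*$. For larger $s$, fix $\tau\in[1-2\Delta,1)$ with $p(\tau)<1$, and use $n(s)\le d-n(\tau-s)$ for $s\le\tau$. This gives
\[
\int_{1-a_1}^1n\le2d\Delta+\int_0^{a_1}(d-n)\le(d-n^*)a_1+Cy\delta.
\]
Now (b) yields
\[
\om/2-y\nu\le h(1)-h(1/2)\le(m+7-y)/2+Cy\delta.
\]
As $m<\om+1$, we conclude that $y\le9$. This proves the first assertion.

For $s\le\nu$, (b) gives $h(1/2)-h(s)\le(k+2)(\nu-s+C\la)+C\nu$, which implies \eqref{h1}. Every $s\in[3\nu/2,1/2)$ is far, and $\int_s^1p\le(2\nu-s)_++C\la$. So \eqref{h2} follows from (b) and \eqref{far}.
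\end{proof}

From now on we use only the profile of $X$. We will show that for some $\e_0>0$ and \emph{every} $f$ with $\|f\|_2=1$,
\begin{equation}\label{goal}
\int_X|Ef|^2\lessapprox R^{1-2\nu-\e_0}.
\end{equation}
This contradicts \eqref{large}. Indeed, $|Ef|^2$ is dominated by its convolution with a rapidly decaying weight, and a translate of $Ef$ is the extension of a modulation of $f$.

Let $a$ minimize $h(s)-\frac34ks$ on $[0,\nu]$. By \eqref{h1}, $a\le C\la$, and
\begin{equation}\label{h3}
h(s)-h(a)\ge\tfrac34k(s-a)\qquad(a\le s\le\nu).
\end{equation}
Define
\[
z_1=\frac{2ka}{k-4},\qquad z_2=z_1-\frac{2h(a)}{d+1},\qquad z_0=2\nu+z_2+\frac{\eta\nu}k,\qquad r=R^{z_0}.
\]
Then $0\le z_2\le z_1\le C\la$ and $2\nu\le z_0\le2\nu+C\la\le3\nu$.

For $\Omega\subset\ZR^d$, let $\cP(\Omega)$ be the least constant such that $\int_X|G|^2\le\cP(\Omega)\|G\|_2^2$ whenever $\widehat G$ is supported in $\Omega$. We need a consequence of refined decoupling due to Carbery, Iliopoulou and Wang \cite[Theorem 1.2]{CIW}. For the sphere in $\ZR^j$, $j\ge2$, every weight $w$ and every $\e>0$,
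\begin{equation}\label{CIW}
\int_{B(0,\rho)}|Ef|^2w\lesssim_\e\rho^\e\sup_T\Big(\int_Tw^{\frac{j+1}2}\Big)^{\frac2{j+1}}\|f\|_2^2,
\end{equation}
where $T$ runs over tubes of radius $\rho^{1/2}$ and length $\rho$.

\begin{lemma}\label{lem-dec}
Let $P$ be a subspace of dimension $j\ge2$, let $0\le z\le1$ and $1/2\le\varrho\le2$. If $\Omega$ lies within $O(R^{-z})$ of both $P$ and $\varrho\,\ZS^{d-1}$, then $\cP(\Omega)\lessapprox R^{-2h(z/2)/(j+1)}$.
\end{lemma}

\begin{proof}
Put $\rho=R^z$. The function $G$ is locally constant along $P^\perp$ at scale $\rho$. So $\int_X|G|^2\lesssim\int|G|^2w$, where $w\le1$ is an average of translates of $1_X$ along $P^\perp$ at that scale. On each plane parallel to $P$, the mean of $w$ over any $\rho^{1/2}$-ball is $\lessapprox R^{-h(z/2)}$. The restriction of $G$ to the plane has spectrum within $O(1/\rho)$ of a sphere. Localize it to $\rho$-balls by band-limited cutoffs, slice the spectrum into spheres, and apply \eqref{CIW} and Cauchy--Schwarz in the radius. Finally, sum over the balls and integrate over the planes.
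\end{proof}

Partition $\ZS^{d-1}$ into caps $\theta$ of diameter $\sim R^{-1/2}$, with centers $\xi_\theta$. For each lattice $R^{1/2}$-cube $Q$ that meets $X$, let $\phi_Q$ be a Schwartz function adapted to $Q$, with $|\phi_Q|\ge1$ on $Q$ and spectrum in $B(0,R^{-1/2})$. Put $m_Q(\theta)=\|\phi_QE(f1_\theta)\|_2^2$, and regard $m_Q$ as a measure on the caps. The trace inequality $\int_{B(x,R)}|Ef|^2\lesssim R\|f\|_2^2$ gives
\begin{equation}\label{mass}
\sum_Q\sum_\theta m_Q(\theta)\lesssim R.
\end{equation}
Let $\Theta$ be a set of caps, $f_\Theta$ the restriction of $f$ to their union, and $\Omega$ any set that contains the $R^{-1/2}$-neighborhood of that union. Then
\begin{equation}\label{local}
\int_{X\cap Q}|Ef_\Theta|^2\lesssim\cP(\Omega)\,m_Q(\Theta).
\end{equation}
Define
\[
W_j(Q)=\Big(\sum_{\theta_1,\dots,\theta_j}m_Q(\theta_1)\cdots m_Q(\theta_j)\,|\xi_{\theta_1}\wedge\dots\wedge\xi_{\theta_j}|\Big)^{1/j}.
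\]

Given a set of caps, normalize $m_Q$ on it, and let $l_1^2\ge\dots\ge l_d^2$ be the eigenvalues of the second moment matrix of $\xi_\theta$. By Cauchy--Binet, the mean square of the wedge of $j$ independent samples is at least $(l_1\cdots l_j)^2$. The wedge is at most $1$, so its mean obeys the same bound. By Chebyshev's inequality, half of the mass lies in a box centered at $0$ with sides $O(l_i)$. Remove these caps and repeat. After $O(\log R)$ steps the remaining mass is below $R^{-100d}$ and can be ignored. We have split the caps into $O(\log R)$ pieces $\Theta$. Each has its centers in a box with sides $O(l_i)$, and
\begin{equation}\label{wedge}
(l_1\cdots l_j)^{2/j}\,m_Q(\Theta)\le W_j(Q)\qquad(1\le j\le d).
\end{equation}
Let $j(\Theta)$ be the number of $i$ with $l_i>1/r$. The piece is \textbf{broad} if $j(\Theta)>k$ and \textbf{narrow} otherwise.

\subsection{Broad case}

Consider a piece with $j(\Theta)=j>k$. For $i\le j$ we have $l_i\ge R^{-3\nu}$, so $\max(l_i,R^{-\nu})\le l_i^{1/3}$. Enlarge the box to a box $\Omega$ with sides $O(\max(l_i,R^{-\nu}))$. By Schur's test and \eqref{h1},
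\[
\cP(\Omega)\lesssim|\Omega|\sup_x|X\cap B(x,R^\nu)|\lessapprox R^{(j-k)\nu+C\delta}(l_1\cdots l_j)^{1/3}.
\]
The pieces for which the right side is at most $R^{-3\nu}$ contribute $\lessapprox R^{1-3\nu}$ in total, by \eqref{mass} and \eqref{local}.

For the other pieces, $l_1\cdots l_j\ge R^{-C\delta(j-k)}$. Such a piece lies within $O(R^{-2\nu})$ of a $j$-dimensional subspace. Lemma \ref{lem-dec} with $z=2\nu$, together with \eqref{h1} and \eqref{wedge}, gives
\begin{equation}\label{broad}
\int_{X\cap Q}|Ef_\Theta|^2\lessapprox R^{-2\nu+C\delta(j-k)/j}\,W_j(Q).
\end{equation}

We use Guth's endpoint multilinear Kakeya inequality \cite{G}, in the form of Carbery and Valdimarsson \cite[Theorem 1]{CV}. If $2\le j\le d$, and $T$ runs over tubes of radius $1$ with directions $\xi_T$ and weights $a_T\ge0$, then
\[
\int\Big(\sum_{T_1,\dots,T_j}|\xi_{T_1}\wedge\dots\wedge\xi_{T_j}|\prod_ia_{T_i}1_{T_i}\Big)^{\frac1{j-1}}\lesssim\Big(\sum_Ta_T\Big)^{\frac j{j-1}}.
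\]
By the wave packet decomposition, $m_Q(\theta)\le\sum_{T\parallel\xi_\theta}a_T1_T$ on $Q$, up to a rapidly decaying error. Here the tubes have radius $R^{1/2+o(1)}$, and the sum of all the $a_T$ is $\lessapprox R^{1/2}$. Hence the $\ell^{j/(j-1)}$ norm of $(W_j(Q))_Q$ is $\lessapprox R^{1/2}$. The number of cubes $Q$ is $\lessapprox R^{d/2-h(1)+h(1/2)}\le R^{\al/2+C\nu}$. By H\"older's inequality,
\[
\sum_QW_j(Q)\lessapprox R^{1-\frac{j-\al}{2j}+\frac{C\nu}j}.
\]
Since $j-\al\ge b(j-k)$ and $\delta$ is small, the sum of \eqref{broad} over all cubes and pieces is $\lessapprox R^{1-2\nu-b/(4d)}$. This is acceptable for \eqref{goal}.

\subsection{Narrow case}\label{sec-nr}

Let $P$ be a $k$-dimensional subspace, and let $\Omega$ be the set of points within $O(1/r)$ of both $P$ and $\ZS^{d-1}$. By \eqref{mass} and \eqref{local}, it suffices to prove
\begin{equation}\label{narrow}
\cP(\Omega)\lessapprox R^{z_2}/r=R^{-2\nu-\eta\nu/k}.
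\end{equation}
The main tool is the next lemma. Here $e^{it\Delta}$ has multiplier $e^{-it|\xi|^2}$.

\begin{lemma}\label{lem-res}
Let $\Gamma\ge\tau\ge1$, with $\Gamma$ large in terms of $k$. Let $A_1,A_2\subset\ZR^k$ be unions of lattice unit cubes. Suppose that each lies in a $\tau$-ball and has at most $\Gamma$ cubes meeting any $\tau^{1/2}$-ball. If $g_i$ is supported in $A_i$, then
\[
\int_\tau^{2\tau}|\langle e^{it\Delta}g_1,g_2\rangle|\,dt\lesssim\Big(\Gamma^{C/k}\tau^{-k/2}|A_1|^{1/2}|A_2|^{1/2}+\Gamma^{-1}\Big)\|g_1\|_2\|g_2\|_2,
\]
where $C$ is an absolute constant.
\end{lemma}

The dispersive estimate gives this bound with $\tau$ in place of $\Gamma^{C/k}$.

\begin{proof}
All constants $C$ in this proof are absolute. Put $M=\tau^{k/2}$, so that $|A_i|\lesssim\Gamma M$. For unions of cubes $A\subset A_1$ and $A'\subset A_2$, let $N_t(A,A')$ be the norm of $1_{A'}e^{it\Delta}1_A$. The kernel has modulus $\sim M^{-1}$, so
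\begin{equation}\label{HS}
N_t(A,A')\lesssim M^{-1}|A|^{1/2}|A'|^{1/2}.
\end{equation}
For the same reason, if $N_t(A,A')\ge\Gamma^{-O(1)}$, then the top normalized singular functions are bounded by $\Gamma^{O(1)}M^{-1/2}$.

Suppose that $N_t(A,A_2)\ge\Gamma^{-2}$ for some $t\in[\tau,2\tau]$, and let $g$ be the singular function on $A$. H\"older's inequality and Plancherel's theorem give
\[
\Gamma^{-8}\le|A_2|\,\|e^{it\Delta}g\|_4^4\lesssim|A_2|M^{-2}\big\||g|*|g|\big\|_2^2\le\Gamma^CM^{-3}\|1_A*1_A\|_2^2.
\]
The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} states that a finite set $S\subset\ZZ^k$ with at least $(\#S)^3/T$ additive quadruples, $T\ge2$, has a subset $S'$ with $\#S'\ge T^{-C}\#S$ and $\#(S'-S')\le T^C\#S$. So $A$ contains a union of cubes $A^*$ with
\[
|A^*|\ge\Gamma^{-C}M,\qquad|A^*-A^*|\le\Gamma^CM.
\]
Removing such sets one at a time, we split $A_1$ into at most $\Gamma^C$ of them and a remainder $A$ with $N_t(A,A_2)<\Gamma^{-2}$ for all $t$. We split $A_2$ in the same way. The remainders contribute $O(\tau\Gamma^{-2})$.

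Fix pieces $A\subset A_1$ and $A'\subset A_2$. Call $t$ \emph{resonant} if $N_t(A,A')\ge\Gamma^{-C_1}$. For $C_1$ large, the nonresonant times of all pairs of pieces contribute $O(\Gamma^{-1})$. If $t$ is resonant, there are functions $|G|\le1_A$ and $|G'|\le1_{A'}$ with
\[
\Big|\iint G(x)G'(y)e^{-ix\cdot y/2t}\,dx\,dy\Big|\ge\Gamma^{-C}M^2.
\]
Let $t'$ be resonant as well, with $|t-t'|\ge1$. Multiply this integral by the conjugate of the one for $t'$, written in the variables $x+x_0$ and $y+y_0$. The pair $(x_0,y_0)$ ranges over $(A-A)\times(A'-A')$, a set of measure at most $\Gamma^CM^2$. Fix the best pair and absorb the phases that depend on one variable only. We get new functions $|G|\le1_A$ and $|G'|\le1_{A'}$ with
\begin{equation}\label{diff}
\Big|\iint G(x)G'(y)e^{-i\beta x\cdot y}\,dx\,dy\Big|\ge\Gamma^{-C}M^2,\qquad\beta=\frac1{2t}-\frac1{2t'}.
\end{equation}

We bound this integral by the large sieve. Put $\rho=1/(|\beta|\tau)\sim\tau/|t-t'|$. Both sets have density $\lesssim D:=\Gamma(\rho^{-k}+M^{-1})$ in $\rho$-balls. The function $|\widehat{G'}(\beta x)|$ is locally constant at scale $\rho\lesssim\tau$. Let $w$ be a weight adapted to the $\tau$-ball around $A$, with spectrum in $B(0,1/\tau)$. Then
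\[
\int_A|\widehat{G'}(\beta x)|^2dx\lesssim D\int|\widehat{G'}(\beta x)|^2w(x)\,dx\lesssim D\cdot\tau^k|A'|D\rho^k,
\]
where the last step follows by expanding the square. By Cauchy--Schwarz, the left side of \eqref{diff} is $\lesssim\Gamma^2M^2(\rho^{-k/2}+(\rho/\tau)^{k/2})$.

Thus two resonant times satisfy either $|t-t'|\le\Gamma^{C/k}$ or $|t-t'|\ge\tau\Gamma^{-C/k}$. So the resonant times of a pair of pieces have measure $\lesssim\Gamma^{C/k}$. Use \eqref{HS} at these times, and sum over the pairs by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of \eqref{narrow}]
By duality, we must show $r\int_\Omega|\widehat g|^2\lessapprox R^{z_2}$ for $g$ supported in $X$ with $\|g\|_2=1$. Write $x=(x',x'')\in P\times P^\perp$. We have
\begin{equation}\label{circle}
r1_\Omega(\xi)\lesssim\sum_\theta\psi_\theta(\xi)^2\,\zeta(r\xi'')\int\chi(t/r)e^{it(1-|\xi|^2)}\,dt.
\end{equation}
Here $\chi\in C_c^\infty(-1,1)$ has $\widehat\chi\ge0$, and $\zeta\ge0$ is a bump function. The $\psi_\theta$ are boundedly overlapping bumps at scale $R^{-a}$, supported in $\{1/2\le|\xi|\le2\}$.

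Split the integral smoothly at $|t|\sim R^{z_1}$. The multiplier from the short times is $O\big(R^{z_1}(1+R^{z_1}||\xi|-1|)^{-2}\big)$. Apply Lemma \ref{lem-dec} with $j=d$ to shells of thickness $R^{-z_1}$. Since $z_1/2\ge a$, this part contributes $\lessapprox R^{z_1-2h(a)/(d+1)}=R^{z_2}$.

Put $g_\theta=\psi_\theta(D)g$, so that $\sum_\theta\|g_\theta\|_2^2\lesssim1$. It remains to show, for $\tau=R^z$ with $z_1\le z\le z_0$, that
\begin{equation}\label{off}
\int_\tau^{2\tau}|\langle e^{it\Delta}\zeta(rD'')g_\theta,g_\theta\rangle|\,dt\lessapprox\|g_\theta\|_2^2,
\end{equation}
up to rapidly decaying errors. Negative times follow by conjugation.

Cut $g_\theta$ smoothly into boxes $\Box$ with side $R^{z-a}$ in $x'$ and side $r$ in $x''$. Because $z\ge2a$, the pieces still have frequencies within $R^{-a+o(1)}$ of $\theta$. So, over the whole time interval, each box interacts with $\lessapprox R^a$ boxes. Also $g_\theta$ is negligible outside the $R^{a+o(1)}$-neighborhood $X^*$ of $X$, and $|X^*\cap\Box|\lessapprox|\Box|R^{h(a)-h(z-a)}$.

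The kernel in \eqref{off} is the Schr\"odinger kernel on $P$ times a function of $(t,x''-y'')$ of size $O(r^{-m})$. At a fixed time, the interaction of two boxes therefore has norm
\[
\lesssim\tau^{-k/2}r^{-m}\max_\Box|X^*\cap\Box|\lessapprox R^{\Lambda(z)},\qquad\Lambda(z):=\frac k2(z-2a)+h(a)-h(z-a).
\]
At that time each box interacts with $\lessapprox1$ boxes, so \eqref{off} holds if $z+\Lambda(z)\le0$. For $z_1\le z\le\nu+a$, \eqref{h3} gives $z+\Lambda(z)\le z-\frac k4(z-2a)\le0$. For $\nu+a\le z\le1.9\nu$, \eqref{h1} gives $z+\Lambda(z)\le(2-k/20+C/\delta)\nu\le0$.

Now let $1.9\nu\le z\le z_0$. By \eqref{h2},
\[
\Lambda(z)\le\frac k2(z-2a)+h(a)-(k+\eta)\nu+2(2\nu+a-z)_++C\delta\nu.
\]
The right side increases with $z$. Moreover
\[
\frac k2(z_2-2a)+h(a)=\frac{4ka}{k-4}+\frac{m+1}{d+1}h(a)\le Cma\le C\delta\nu.
\]
Evaluating at $z_0$, we find $\Lambda(z)\le-\eta\nu/2+C\delta\nu$.

By \eqref{h1}, the number of unit cubes that meet $X^*$ in a $\tau^{1/2}$-ball is $\lessapprox R^{da+dz/2-h(z/2)}\le R^{m\nu+Cd\la}$. So Lemma \ref{lem-res} applies to the slices $x''=\mathrm{const}$ of two boxes, with $\Gamma=R^{Cd\delta\nu}$. Integrate its conclusion over both slice variables, using Cauchy--Schwarz, and sum over the interacting pairs of boxes. The left side of \eqref{off} is then
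\[
\lessapprox R^a\big(\Gamma^{C/k}R^{\Lambda(z)}+\Gamma^{-1}\big)\|g_\theta\|_2^2\le\big(R^{C\delta\nu-\eta\nu/2}+1\big)\|g_\theta\|_2^2.
\]
We choose $C_*=2C$, with this last constant $C$. Then \eqref{off} holds.
\end{proof}

This proves \eqref{goal}, and hence Theorem \ref{thm-main}, given Proposition \ref{prop}.

\section{Proof of Proposition \ref{prop}}\label{sec-prop}

\begin{intu}
We follow a random wave packet through a random point of $X$. Suppose that its direction is undetermined at scale $K^{-u}$, and that the time at which it meets $X$ is undetermined at scale $K^{s+u}$. Move along one packet from time $t$ to time $t'$, and return along another. This translates $X$ by $(t-t')(v-v')$ and leaves its statistics unchanged. So at scale $K^s$ the set $X$ is full in the direction $v-v'$. On the other hand, interference at scale $K^s$ can concentrate the wave only in directions along which the frequency branches at scale $K^{-s}$. Two scales can therefore use the same direction only if time is determined at their sum.
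\end{intu}

Given $\e$, we choose large integers $M$, $K$ and $L$, in this order, and then take $R$ large. Let $J$ be the least integer with $K^{2J}\ge R$, and put $\ell=\log K$. In this section the scales $s,u,\tau$ are integers. Implicit constants may depend on $d$ and $M$, but \emph{not} on $K$, $L$ or $R$.

We write $\HH$ for Shannon entropy and $\II$ for mutual information. If two variables determine each other up to $O(1)$ choices, exchanging them alters any entropy by $O(1)$. We also use Gibbs' inequality $\HH(W)+\EE\log\phi(W)\le\log\sum_w\phi(w)$.

\subsection{A random line}

For $0\le j\le J$, cut $[-2,2)^d$ into $K^{jd}$ equal cubes $\theta$, the cubes of generation $j$. With $f$ as in \eqref{large}, put
\[
F_\theta=E(f1_\theta),\qquad A(\theta,\cdot)=|F_\theta|^2*w_j,\qquad w_j(x)=K^{-jd}(1+K^{-j}|x|)^{-d-1}.
\]
For any set $\Theta$ of cubes of generation $j$, local orthogonality gives
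\begin{equation}\label{orth}
\Big|\sum_{\theta\in\Theta}F_\theta\Big|^2*w_j\lesssim\sum_{\theta\in\Theta}A(\theta,\cdot).
\end{equation}
We also have
\begin{equation}\label{const}
A(\theta,x+tv+z)\sim A(\theta,x)\quad\text{if }\dist(v,\theta)\lesssim K^{-j},\ |t|\lesssim K^{2j},\ |z|\lesssim K^j.
\end{equation}
Indeed, $2v\cdot\xi=1+|v|^2-|\xi-v|^2$ on the sphere. Hence $F_\theta(\cdot+tv)$ is the convolution of $F_\theta$ with a kernel of size $O(w_j)$, and $w_j*w_j\lesssim w_j$.

In each unit cube of $X$ mark a point where $|Ef|$ is largest, and let $x$ be a uniformly random marked point. Choose cubes $\theta_0\supset\theta_1\supset\dots\supset\theta_J$ successively. Given $x$ and $\theta_j$, a child $\theta'$ of $\theta_j$ is chosen with probability $A(\theta',x)/S_j$, where $S_j$ is the sum of $A(\theta',x)$ over the children. Write $A_j=A(\theta_j,x)$, and set $\theta_j=\theta_J$ for $j>J$. Independently, let $t$ be uniform in $\{0,\dots,K^{2J}-1\}$.

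Let $v_u$ be the center of $\theta_u$, and put
\[
y_u=x-tv_u,\qquad\theta=\theta_J,\qquad v=v_J,\qquad y=y_J.
\]
Note that $y_0=x$. Let $[t]_\tau$ be the $K$-adic interval of length $K^\tau$ that contains $t$. For $z\in\ZR^d$, let $[z]_s$ be the cube that contains $z$ in the grid $z_*+K^s\ZZ^d$, where $z_*$ is uniform in $[0,K^{3J})^d$. Let $U$ be a sample of $M$ independent uniform elements of $\{0,\dots,J-1\}$. Both $z_*$ and $U$ are independent of everything else. All conditional laws and entropies are taken with $z_*$ and $U$ fixed.

We now define the data that will produce $n$ and $p$.

\emph{Times.} For $1\le\tau\le2J$ let $\cT_\tau=([t]_\tau,[y]_{\lceil\tau/2\rceil},\theta)$. Let $B$ be the random set of $\tau$ for which
\[
\inf_{t'}\EE\big(|t-t'|\,\big|\,\cT_\tau\big)\le K^{\tau-1}.
\]
Call $(s,u)$ \emph{admissible} if $0\le u<s$ and $s+u<2J$. Call it \emph{free} if, in addition, $s+u-\kappa\notin B$ for some $\kappa\in\{d+8,d+9\}$.

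\emph{Directions.} For $u<J$ let $\Sigma_u$ be the covariance matrix of $K^uv$ given $([x]_{u+1},\theta_u)$. Let $V(u)$ be the span of its eigenvectors with eigenvalue at least $K^{-d-2}$. Let $\widetilde V(u)$ be a nearest point to $V(u)$ in a fixed $K^{-2}$-net of the Grassmannian, and put $Z=(\widetilde V(u))_{u\in U}$.

\emph{Sparse directions.} For subspaces $F$ and $V$, let $F\ominus V\subset F$ be the span of the singular vectors of $\pi_V|_F$ with singular value at most $1/10$. Given $0\le s<2J$, start from $F=\ZR^d$ and go through $U$ in increasing order. Whenever $(s,u)$ is free, replace $F$ by $F\ominus\widetilde V(u)$. Call the result $F(s)$, and put
\[
N(s)=F(s)\ominus V(s)^\perp\quad(s<J),\qquad N(s)=F(s)\quad(s\ge J).
\]

Partition each Grassmannian into $O(1)$ classes of diameter at most $1/10$. The \emph{type} $Y$ consists of $Z$, $B$ and the classes of all the $N(s)$. For large $R$ it takes $e^{O(J)}$ values.

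The following quantities are computed under the law conditioned on the value of $Y$:
\begin{align*}
\Delta(s,u,\tau;F)&=\ell\dim F-\HH\big([\pi_Fy_u]_s\,\big|\,[y_u]_{s+1},[t]_\tau,\theta_u\big),\\
\Gamma_\tau(s,u)&=\HH\big([t]_{\tau-1}\,\big|\,[t]_\tau,[y_u]_s,\theta_u\big),\qquad\gamma_\tau=\Gamma_\tau(\lceil\tau/2\rceil,J).
\end{align*}
We omit $F$ when $F=\ZR^d$. For $u\in U$ put
\[
D(s,u)=\Delta(s,u,s+u)-\Delta(s,u,s+u;\widetilde V(u)^\perp).
\]
Up to $O(1)$, this is $\ell\dim\widetilde V(u)$ minus the entropy of $[y_u]_s$ given
\begin{equation}\label{cond}
[\pi_{\widetilde V(u)^\perp}y_u]_s,\quad[y_u]_{s+1},\quad[t]_{s+u},\quad\theta_u.
\end{equation}
In particular $-O(1)\le D(s,u)\le O(\ell)$.

\subsection{Saturation}

\begin{lemma}\label{lem-sat}
The sum of $D(s,u)$ over all free pairs with $u\in U$ has expectation $O(J)$.
\end{lemma}

\begin{proof}
We treat each sample $u\in U$ and each $\kappa\in\{d+8,d+9\}$ separately. The scales $s<3L$ contribute $O(L\ell)=o(J)$. For the other admissible $s$, let $\tau=s+u-\kappa$, let $t_0$ be the left endpoint of $[t]_\tau$, and put
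\[
q=x-(t-t_0)v,\qquad\cC=([t]_\tau,[q]_{s+L},\theta_u).
\]
Then
\begin{equation}\label{shear}
y_u=q-t_0v_u+(t-t_0)(v-v_u),
\end{equation}
and the last term is $O(K^{s-\kappa})$.

Call an error \emph{negligible} if its expectation, summed over $s$ and divided by $J$, can be made arbitrarily small by taking $L$ and then $R$ large. Say that one variable \emph{almost determines} another if a function of the first equals the second outside an event of negligible probability. Because $z_*$ is random, knowing one of our points to within $O(K^j)$ almost determines its cube of side $K^{j+L}$.

\emph{Step 1: independence.} Given $\cC$, and up to negligible errors in total variation,
\begin{enumerate}
\item[(i)] $[t]_{\tau-L}$ is independent of $(\theta_{u+L},[q]_{s-L})$;
\item[(ii)] $(\theta_{u+L},Z)$ is independent of $([t]_{\tau-L},[y_u]_{s-L})$.
\end{enumerate}

For (i), fix $\tau$ and write $\cC_u$ for $\cC$ as $u$ varies. These variables become finer as $u$ increases, and $\cC_{u+2L}$ determines $(\theta_{u+L},[q]_{s-L})$. By the chain rule,
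\[
\sum_u\II([t]_{\tau-L};\cC_{u+2L}\,|\,\cC_u)\le2L^2\ell.
\]
The sum over all pairs $(s,u)$ is thus $o(J^2)$. Since $u$ is uniform, Pinsker's inequality gives (i).

For (ii), fix $u$ and let $\cD_s=([t]_{s+u},[y_u]_s,\theta_u)$. These variables become finer as $s$ decreases. Hence
\[
\sum_s\II(\theta_{u+L},Z;\cD_{s-2L}\,|\,\cD_{s+2L})\le4L\,\HH(\theta_{u+L},Z\,|\,\theta_u),
\]
which is bounded independently of $J$. By \eqref{shear}, $\cD_{s-2L}$ almost determines $\cC$, and $\cC$ almost determines $\cD_{s+2L}$. Also $\cD_{s-2L}$ determines $([t]_{\tau-L},[y_u]_{s-L})$. So Pinsker's inequality gives (ii).

\emph{Step 2: almost periods.} Let $\varphi$ be the Gaussian density at scale $K^s$. For signed measures put $\|\rho\|_*=\|\rho*\varphi\|_1$, and let $T_w$ denote translation by $w$. Condition on $\cC$. Let $\rho$ be the law of $y_u$, and $\rho_t$ its law given also $[t]_{\tau-L}$. Let $\rho'_v$ be the law of $q-t_0v_u$ given also $\theta_{u+L}$.

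Moving mass by $O(K^{s-L})$ changes a probability measure by $O(K^{-L})$ in $\|\cdot\|_*$. Therefore (i), (ii) and \eqref{shear} show that
\[
\|\rho_t-T_{(t-t_0)(v-v_u)}\rho'_v\|_*
\]
is negligible. By (i), this remains true when $t$ and $v$ are sampled independently given $\cC$. Take independent samples $t,t',v,v'$ and use all four combinations. We find that $\|T_w\rho_{t'}-\rho_{t'}\|_*$ is negligible, where $w=(t-t')(v-v')$. As $|w|\lesssim K^{s-\kappa}$, Taylor's formula shows that $\|\partial_w(\rho_{t'}*\varphi)\|_1$ is $O(K^{-2\kappa})$ plus a negligible error.

Define the seminorm $|e|_\cC=K^s\|\partial_e(\rho*\varphi)\|_1\lesssim|e|$, and put
\[
\sigma=K^{-\tau}\inf_{t'}\EE(|t-t'|\,|\,\cC),\qquad\chi=K^u\,\EE(|v-v'|_\cC\,|\,\cC).
\]
Average the last estimate first in $t$, and then in $t'$ using convexity. This shows that $\sigma\chi$ is $O(K^{-\kappa})$ plus a negligible error.

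\emph{Step 3: passage to $V(u)$.} Define $\sigma'$ like $\sigma$, but with the law of $t$ given $\cT_\tau$. Define $\chi'$ like $\chi$, with the same seminorm, but with the law of $v$ given $([x]_{u+1},\theta_u,t)$. Since $u<s$, each of these two variables almost determines $\cC$. By the triangle inequality, $\EE(\sigma'|\cC)\le\sigma$ and $\EE(\chi'|\cC)\le2\chi$, up to negligible errors. Markov's inequality now gives $\sigma'\chi'\lesssim K^{3-\kappa}$, outside an event whose probability is $O(1/K)$ on average over $s$.

Suppose that this bound holds and $\tau\notin B$. Then $\sigma'>1/K$, so $\chi'\lesssim K^{-d-4}$. Recall that $t$ is independent of $(x,\theta)$. A unit vector $e\in V(u)$ can therefore be written as
\[
e=\tfrac12K^{2u}\,\EE\big[\langle v-v',\Sigma_u^{-1}e\rangle(v-v')\big],\qquad|\Sigma_u^{-1}e|\le K^{d+2},
\]
with $v,v'$ sampled as in the definition of $\chi'$. Hence $|e|_\cC\lesssim K^{-2}$. The same bound follows for all unit vectors of $\widetilde V(u)$. Let $G$ be the event that it holds for those vectors. Then $G$ is determined by $(\cC,Z)$, and $\{\tau\notin B\}\setminus G$ has probability $O(1/K)$ on average over $s$.

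\emph{Step 4: entropy.} Condition on a value of $(\cC,Z)$ in $G$. By (ii), the law of $y_u$ is still $\rho$, up to a negligible error in $\|\cdot\|_*$. Add to $y_u$ an independent Gaussian with density $\varphi$. This changes the entropy of $[y_u]_s$ given \eqref{cond} by $O(1)$. Then add an independent uniform vector in $\widetilde V(u)\cap B(0,K^{s+1})$. This changes the law by $O(1/K)$ in total variation, apart from the negligible error, and so changes the entropy by $O(1+\ell/K)$. After both additions the entropy is at least $\ell\dim\widetilde V(u)-O(1)$. So, on average, this lower bound held before the additions.

Now condition also on the bit $1_{\tau\notin B}$, which costs $O(1)$. The event $\{\tau\notin B\}\setminus G$ costs $O(\ell/K)$. Next forget $\cC$, which can only increase the entropy. Finally condition on $Y$. This lowers the entropy by at most
\[
\II\big(Y;[y_u]_s\,\big|\,[y_u]_{s+1},[t]_{s+u},\theta_u,Z\big)+O(1).
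\]
By the chain rule these mutual informations sum over $s$ to at most $\HH(Y)=O(J)$.
\end{proof}

\subsection{Fixing the type}

Call a free pair $(s,u)$, with $u$ not necessarily in $U$, \emph{bad} if $N(s)$ and $N(u)$ contain unit vectors with inner product at least $1/2$.

Fix $s$, add one more uniform sample $u$ to $U$, and run the procedure that defines $F(s)$, breaking ties at random. At most $d$ samples change the subspace. By symmetry, $u$ is one of them with probability at most $d/M$. Suppose that $(s,u)$ is free and $u$ changes nothing. Then the output is still $F(s)$, and $\pi_{\widetilde V(u)}$ has norm at most $1/10$ on $N(s)\subset F(s)$. Unit vectors of $N(u)$ are within $1/10$ of $V(u)$, so the pair is not bad. Hence the expected number of bad pairs is at most $2dJ^2/M$.

If $\tau\in B$, the law of $[t]_{\tau-1}$ given $\cT_\tau$ has entropy $O(1)$. Further conditioning lowers entropy, so $\EE\sum_{\tau\in B}\gamma_\tau=O(J)$.

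By these bounds, Lemma \ref{lem-sat} and Markov's inequality, we can fix $z_*$, $U$ and a value of $Y$ such that:
\begin{enumerate}
\item[(Y1)] this value has probability at least $e^{-O(J)}$;
\item[(Y2)] $\sum_{\tau\in B}\gamma_\tau\lesssim J$;
\item[(Y3)] the sum of $|D(s,u)|$ over the free pairs with $u\in U$ is $O(J)$;
\item[(Y4)] there are at most $20dJ^2/M$ bad pairs for at least one outcome of this type.
\end{enumerate}
From now on, expectations and entropies are conditioned on this value of $Y$. The set $B$, the subspaces $F(s)$ and the numbers $n_s=\dim N(s)$ are then deterministic.

\subsection{The loss of mass}

Put $\mathcal E_j=\Delta(j,J,2j)-\EE\log(A_j/S_j)$.

\begin{lemma}\label{lem-mass}
We have $\mathcal E_j\ge-O(1)$, and
\[
\sum_{\tau=1}^{2J}(\ell-\gamma_\tau)+\sum_{j<J}\mathcal E_j\le2\nu\log R+O(J).
\]
\end{lemma}

\begin{proof}
Fix $([y]_{j+1},[t]_{2j},\theta)$. By \eqref{const}, up to constant factors $S_j$ is fixed and $A_j$ is a function of $[y]_j$. By \eqref{orth}, the sum of this function over the $K^d$ values of $[y]_j$ is $O(K^dS_j)$. Gibbs' inequality gives the first claim.

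The original probability of choosing $\theta$ given $x$ is $(A_J/A_0)\prod_{j<J}A_j/S_j$. By (Y1),
\[
\log(|X|K^{2J})+\EE\log A_0\le\HH(x,t,\theta)+\EE\log A_J+\sum_{j<J}\EE\log(A_j/S_j)+O(J).
\]
The left side is at least $2J\ell+(1-2\nu)\log R-O(J)$, by \eqref{large}. The chain rule gives
\[
\HH(x,t,\theta)=\HH([y]_J,\theta)+\sum_{\tau=1}^{2J}\gamma_\tau+\sum_{j<J}\big(d\ell-\Delta(j,J,2j)\big)+O(1).
\]
Finally, by \eqref{const}, Gibbs' inequality and the trace inequality,
\[
\HH([y]_J,\theta)+\EE\log A_J\le\log\Big(K^{-dJ}\sum_\theta\int_{|z|\lesssim K^{2J}}A(\theta,z)\,dz\Big)+O(1)\le(2-d)J\ell+O(1).
\]
Combine these relations, using $2J\ell=\log R+O(\ell)$.
\end{proof}

The next lemma says that the wave cannot concentrate along $V(j)^\perp$.

\begin{lemma}\label{lem-flat}
For $j<J$,
\[
\EE\log(A_j/S_j)\le\ell\,\EE\dim V(j)-\HH\big([\pi_{V(j)}x]_j\,\big|\,[x]_{j+1},[t]_j,\theta\big)+O(1).
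\]
\end{lemma}

\begin{proof}
Fix $Q=[x]_{j+1}$ and $\theta_j$. This fixes $V=V(j)$ and the original conditional mean $\bar v$ of $v$. It also fixes $S_j$ and the numbers $A(\theta',x)$ for the children $\theta'$, up to constant factors. Write $F_{\theta_j}=F'+F''$, where $F''$ collects the children at distance more than $K^{-j-1}$ from $\bar v+V$.

By Chebyshev's inequality these children have total probability $O(K^{-d})$. So \eqref{orth} and $w_j\le K^dw_{j+1}$ give $|F''|^2*w_j\lesssim S_j$ on $Q$.

The function $|F'|$ is locally constant on translates of a box with side $K^j$ along $V$ and side $K^{j+1}$ along $V^\perp$. Let $\psi$ be an $L^1$-normalized weight adapted to this box, with decay exponent $10d$, and put $\Phi=|F'|^2*\psi*w_j$. Then $A_j\lesssim\Phi+S_j$ on $Q$. Up to constant factors, $\Phi$ depends there only on $[\pi_Vx]_j$. Its mean over a bounded dilate of $Q$ is $\lesssim|F'|^2*w_{j+1}\lesssim S_j$. Thus the sum of $\Phi+S_j$ over the values of $[\pi_Vx]_j$ is $O(K^{\dim V}S_j)$. Apply Gibbs' inequality.
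\end{proof}

\subsection{Comparison with the profile}

\begin{lemma}\label{lem-lin}
Let $z$ be a random point in a cube of side $K^{s+1}$, and put $\Delta(F)=\ell\dim F-\HH([\pi_Fz]_s)$. For all subspaces $F,V$,
\[
\Delta(F)\le\Delta(F\ominus V)+\Delta(\ZR^d)-\Delta(V^\perp)+O(1).
\]
\end{lemma}

\begin{proof}
Write $F=F'\oplus F''$ orthogonally, with $F'=F\ominus V$, and let $W=\pi_VF''$. By the singular value decomposition, $F'\subset W^\perp$, and $\pi_{F''}:W\to F''$ has an inverse of norm at most $10$. So at scale $K^s$, the entropy of $\pi_Fz$ given $\pi_{F'}z$ is at least that of $z$ given $\pi_{W^\perp}z$, minus $O(1)$. This says that $\Delta(F)-\Delta(F')\le\Delta(\ZR^d)-\Delta(W^\perp)+O(1)$. Since $V^\perp\subset W^\perp$, we have $\Delta(W^\perp)\ge\Delta(V^\perp)-O(1)$.
\end{proof}

We need two rules for changing the parameters. Let $u\le u'$ and $\tau\le s+u$. Then $[t]_\tau$ and $\theta_{u'}$ determine $y_u-y_{u'}$ to within $O(K^s)$. Hence
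\begin{equation}\label{mono}
\Delta(s,u,\tau;F)\le\Delta(s,u',\tau;F)+O(1),\qquad\Gamma_\tau(s,u')\le\Gamma_\tau(s,u)+O(1).
\end{equation}
Next, for $\tau_1\le\tau_2$, the left side below is a mutual information between $[\pi_Fy_u]_s$ and $[t]_{\tau_1}$. Replacing $[\pi_Fy_u]_s$ by $[y_u]_s$ and using the chain rule, we get
\begin{equation}\label{thick}
\Delta(s,u,\tau_1;F)-\Delta(s,u,\tau_2;F)\le\sum_{\tau_1<\tau\le\tau_2}\big(\Gamma_\tau(s+1,u)-\Gamma_\tau(s,u)\big)+O(1).
\end{equation}
Each summand on the right is nonnegative.

List $U$ as $u_1\le\dots\le u_M$, and put $u_0=0$. Fix $s$ and start from $\Delta(s,0,s)$. For each $i$ with $(s,u_i)$ admissible, in order, make three moves:
\begin{itemize}
\item raise $u$ from $u_{i-1}$ to $u_i$, by \eqref{mono};
\item raise $\tau$ from $s+u_{i-1}$ to $s+u_i$, by \eqref{thick};
\item if $(s,u_i)$ is free, replace $F$ by $F\ominus\widetilde V(u_i)$, at a cost of $D(s,u_i)+O(1)$ by Lemma \ref{lem-lin}.
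\end{itemize}
We arrive at $\Delta(s,u,s+u;F(s))$ for some $u$. If $s\ge J$, this is at most $\ell n_s$.

If $s<J$, it is at most $\Delta(s,J,s;F(s))+O(1)$. Given $[t]_s$ and $\theta$, we may replace $y$ by $x$ in this quantity. Apply Lemma \ref{lem-lin} with $V=V(s)^\perp$, for each value of $([x]_{s+1},[t]_s,\theta)$, and then Lemma \ref{lem-flat}. This gives
\[
\Delta(s,J,s;F(s))\le\ell n_s+\mathcal E_s+\big(\Delta(s,J,s)-\Delta(s,J,2s)\big)+O(1).
\]
We bound the difference in parentheses by \eqref{thick}.

Now fix $\tau$ and add the terms $\Gamma_\tau(s+1,u)-\Gamma_\tau(s,u)$ that have appeared, over all $s$. They occur only when $s<\tau\le2s$. Those with $u=J$ telescope to at most $\ell-\gamma_\tau$. Those with $u=u_i$ have $\tau-u_i\le s<\tau-u_{i-1}$, and they telescope within each such block. By \eqref{mono}, passing from one block to the next costs $O(1)$, and the last value of $\Gamma_\tau$ with $s\ge\tau/2$ is at least $\gamma_\tau-O(1)$. So these terms sum to at most $\ell-\gamma_\tau+O(1)$ as well. With (Y3), we obtain
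\begin{equation}\label{account}
\sum_{s_1\le s<s_2}\Delta(s,0,s)\le\sum_{s_1\le s<s_2}\big(\ell n_s+(\mathcal E_s)_+\big)+2\sum_{s_1<\tau\le2s_2}(\ell-\gamma_\tau)+O(J).
\end{equation}
Here and below, terms with indices out of range are zero.

The left side of \eqref{account} is at least $d\ell(s_2-s_1)-\HH([x]_{s_1})+\HH([x]_{s_2})$. Bound $\HH([x]_{s_1})$ above by the logarithm of the number of cubes that meet $X$. Bound $\HH([x]_{s_2})$ below using (Y1) and the density of $X$. The left side of \eqref{account} is then at least
\begin{equation}\label{lower}
\Big(h\big(\tfrac{s_2}{2J}\big)-h\big(\tfrac{s_1}{2J}\big)\Big)\log R-O(J).
\end{equation}

\subsection{Removing the bad pairs}

Green's arithmetic removal lemma \cite[Theorem 1.5]{Gr} states the following. For every $\e'>0$ there is $\delta'>0$ such that, if three subsets of an abelian group of order $N$ admit at most $\delta'N^2$ solutions of $s+u=\tau$, then all solutions can be destroyed by deleting at most $\e'N$ elements from each subset.

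Let $B'=B+d+9$, and let $T$ be the set of $0\le\tau<2J$ with $\{\tau,\tau+1\}\not\subset B'$. An admissible pair is free exactly when its sum lies in $T$. We apply the removal lemma in $\ZZ/4J\ZZ$ to the following triples $(S,S',T)$:
\begin{itemize}
\item $S=S'$ is the set of $s$ for which $N(s)$ lies in a given class of nonzero subspaces;
\item $S=\{s:n_s=i\}$ and $S'=\{s:n_s=i'\}$, where $i+i'>d$.
\end{itemize}
The number of triples depends only on $d$. In each of them, a solution with $s\ne u$ gives a bad pair for every outcome of our type. By (Y4), if $M$ is large, we destroy all solutions by deleting at most $\e J/(10d)$ elements in total. This includes the solutions with $s=u$.

Set $n_s=0$ for every deleted scale $s$, and add $\tau$ and $\tau+1$ to $B'$ for every $\tau$ deleted from $T$. Let $n$ equal $n_s$ on $[\frac s{2J},\frac{s+1}{2J})$. On $[\frac\tau{2J},\frac{\tau+1}{2J})$ let
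\[
p=\max\Big(1_{B'}(\tau),\frac{\ell-\gamma_{\tau-d-9}}\ell\Big)+\frac{(\mathcal E_{\tau/2})_+}\ell,
\]
where the last term is present only for even $\tau$.

Properties (c) and (d) hold because no solutions remain. Divide Lemma \ref{lem-mass} by $2J\ell$ and use (Y2); this gives (a). Likewise \eqref{account} and \eqref{lower} give (b). In both cases the error is at most $\e/2+O(1/\ell)+o(1)$, which is less than $\e$ when $K$ and $R$ are large. Proposition \ref{prop} is proved. \qed

\subsection{Remark}\label{sec-rmk}

We expect equality in \eqref{Du} in the range of Theorem \ref{thm-decay}, but we have not proved it. One loss comes from the error terms in Lemma \ref{lem-prof}. A more serious one is the factor $\Gamma^{C/k}$ in Lemma \ref{lem-res}. The proof of that lemma uses only the bilinear part of the phase $|x-y|^2/4t$, and a pair of very sparse lattices really does have many resonant times. Removing the factor seems to require cancellation from the quadratic part of the phase, across different pairs of pieces.

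\end{document}
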